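\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[te]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\St}{\mathrm{St}}

\title[Finite presentability and elementary equivalence]{Finite presentability is not preserved under elementary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented group that has the same first-order theory as continuum many finitely generated groups which are not finitely presented. By contrast, finite presentability passes to finitely generated elementary subgroups. We also show that, among finitely generated groups, elementary equivalence preserves neither the Hopf property nor the solvability of the word problem.
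\end{abstract}

\maketitle

\section{Introduction}

Two groups are \emph{elementarily equivalent} if they satisfy the same first-order sentences. The \emph{first-order genus} of a finitely generated group $G$ is the set of isomorphism classes of finitely generated groups elementarily equivalent to $G$. A property of finitely generated groups is \emph{preserved under elementary equivalence} if, whenever it holds for $G$, it holds throughout the first-order genus of $G$.

Sela \cite{Sel09} proved that being torsion-free hyperbolic is such a property, and André \cite{And20} removed the assumption on torsion. Avni, Lubotzky and Meiri \cite{ALM19} proved that the first-order genus of an irreducible non-uniform higher-rank lattice in characteristic zero is a single point. In these cases every member of the genus is finitely presented, but this comes out of a structure theory specific to the groups considered. In the other direction, Osin \cite{Osi21} used Baire category in the space of marked groups to produce first-order genera of cardinality $2^{\aleph_0}$; see also the recent work of Kharlampovich, Miasnikov and Osin \cite{KMO26} on wreath products and their central extensions. Osin's method identifies the theories of generic points of a Cantor set of groups, and gives no control on the theory of a prescribed point. As far as we know, it has remained open whether finite presentability itself is preserved under elementary equivalence. Our main theorem shows that it is not.

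\begin{te}\label{main}
There exists a finitely presented group $G$ that is elementarily equivalent to $2^{\aleph_0}$ pairwise non-isomorphic finitely generated groups, none of which is finitely presented.
\end{te}

\begin{rem}
All but countably many of these groups have no recursive presentation. Hence they do not even embed into a finitely presented group.
\end{rem}

\begin{rem}
The group $G$ is the Steinberg group $\St_4(R)$ of an explicit ring $R$, and the other groups are quotients of $G$. By a theorem of Ershov and Jaikin-Zapirain \cite{EJ10}, they all have Kazhdan's property (T).
\end{rem}

The next proposition uses an idea from André's study of elementary subgroups \cite[Section 5]{And19}: a finite presentation can be written inside an existential formula, so that an elementary morphism to a finitely presented group is always split by a retraction. André deduces that the elementary endomorphisms of a finitely presented Hopfian group are automorphisms. This link between first-order logic and retractions also shows that the groups of Theorem \ref{main} cannot be elementary subgroups of $G$ (see paragraph \ref{logic} for definitions).

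\begin{prop}\label{down}
A finitely generated $\exists^+$-elementary subgroup of a finitely presented group is finitely presented. In particular, so is any finitely generated group that realizes the same types as a finitely presented group.
\end{prop}

Thus finite presentability is determined by the types realized in a finitely generated group, but not by its theory. To prove Theorem \ref{main} we obtain elementary equivalences from an infinite supply of retractions.

\begin{de}[\emph{Sequence of direct factors}]\label{factors}
A \emph{sequence of direct factors} of a group $G$ is a sequence $(S_i)_{i\in\N}$ of non-trivial normal subgroups, together with retractions $p_i:G\to S_i$ such that $p_i(S_j)=1$ for $i\neq j$. For $J\subset\N$, we denote by $N_J$ the subgroup generated by the $S_j$ with $j\in J$. For $I\subset \N$, we set \[G_I=G/N_{\N\setminus I}.\]
\end{de}

In other words, $G_I$ is obtained by keeping the factors indexed by $I$ and killing the others. We identify the set of subsets of $\N$ with the Cantor space $\{0,1\}^{\N}$.

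\begin{te}\label{generic}
Let $G$ be a countable group with a sequence of pairwise elementarily equivalent direct factors. Then $G_I$ is elementarily equivalent to $G$ for every $I$ in a comeagre subset of $\{0,1\}^{\N}$.
\end{te}

\begin{co}\label{genus}
If moreover $G$ is finitely generated, then its first-order genus contains $2^{\aleph_0}$ groups that are not finitely presented. This applies to every finitely generated group $G$ such that $G\simeq G\times S$ for some non-trivial group $S$.
\end{co}

The proof of Theorem \ref{generic} is a back-and-forth argument in the spirit of Feferman and Vaught \cite{FV59}. Their theorem does not apply as it stands, since $G$ need not be the sum or the product of the $S_i$. Finitely generated groups satisfying the hypothesis of Corollary \ref{genus} go back to Tyrer Jones \cite{TJ74}, and Baumslag and Miller \cite{BM88} found a non-trivial finitely presented group that maps onto its own square. We need actual direct factors in a finitely presented group. We obtain them from central idempotents in a finitely presented ring, by means of a theorem of Krsti\'c and McCool \cite{KM99}.

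\smallskip

Finally, consider the two other hypotheses that occur in \cite[Section 5]{And19}. Being equationally noetherian depends only on the universal theory. The Hopf property, on the other hand, is not preserved under elementary equivalence, and the same example settles the case of the word problem.

\begin{te}\label{hopf}
There exist two elementarily equivalent finitely generated groups $\Gamma$ and $\Gamma'$ such that
\begin{enumerate}
\item $\Gamma$ is not Hopfian and has solvable word problem;
\item $\Gamma'$ is Hopfian and has unsolvable word problem.
\end{enumerate}
\end{te}

\section{Preliminaries}

\subsection{First-order formulas and types}\label{logic}

An \emph{$\exists^+$-formula} is built from equations by using only $\wedge$, $\vee$ and $\exists$. A subgroup $H$ of $G$ is \emph{elementary} if every tuple of $H$ satisfies the same formulas in $H$ and in $G$. It is \emph{$\exists^+$-elementary} if this holds for $\exists^+$-formulas. The \emph{type} of a tuple is the set of formulas that it satisfies.

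Every formula is equivalent, in all groups, to one whose atomic subformulas have the form $x=y$ or $xy=z$. Given a group $S$, a tuple $s\in S^n$ (possibly empty) and an integer $r\geq 0$, the \emph{$r$-type} $\tp_r(S,s)$ is the set of formulas of this kind, of quantifier rank at most $r$, that are satisfied by $s$ in $S$. Two groups are elementarily equivalent if and only if their empty tuples have the same $r$-type for every $r$. The following lemma is classical (see \cite[Section 3.3]{Hod93}).

\begin{lem}[Fra\"iss\'e, Hintikka]\label{FH}
For fixed $r$ and $n$, there are only finitely many $r$-types of $n$-tuples. Moreover, $\tp_{r+1}(S,s)=\tp_{r+1}(T,t)$ if and only if the following two conditions hold:
\begin{itemize}
\item for every $x\in S$, there exists $y\in T$ such that $\tp_r(S,(s,x))=\tp_r(T,(t,y))$;
\item for every $y\in T$, there exists $x\in S$ such that the same equality holds.
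\end{itemize}
\end{lem}

\subsection{Sequences of direct factors}

Let $(S_i)$ be a sequence of direct factors of a group $G$. We write $N=N_{\N}$.

\begin{lem}\label{basic}
One has $G=S_i\times\ker(p_i)$ for every $i$. For $J\subset\N$, the subgroup $N_J$ is normal and is the direct sum of the $S_j$ with $j\in J$. In addition:
\begin{enumerate}
\item an element $g\in G$ belongs to $N_J$ if and only if $g\in N$ and $p_i(g)=1$ for every $i\notin J$;
\item given $x\in G$, a finite set $E\subset\N$ and elements $y_i\in S_i$ for $i\in E$, there exists $y\in xN$ such that $p_i(y)=y_i$ for $i\in E$ and $p_i(y)=p_i(x)$ for $i\notin E$.
\end{enumerate}
\end{lem}

\begin{proof}
The normal subgroups $S_i$ and $\ker(p_i)$ generate $G$ and intersect trivially, whence the decomposition. Since $S_j\subset\ker(p_i)$ for $j\neq i$, the factors commute pairwise. Thus every $g\in N$ is a finite product $\prod s_i$ with $s_i\in S_i$, and necessarily $s_i=p_i(g)$. This gives the description of $N_J$ and assertion (1). For (2), take $y=x\prod_{i\in E}p_i(x)^{-1}y_i$.
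\end{proof}

\subsection{Steinberg groups}

All rings are associative and unital. A ring is \emph{finitely presented} if it is the quotient of a free ring $\Z\langle X\rangle$, with $X$ finite, by a finitely generated two-sided ideal. For $n\geq 3$, the \emph{Steinberg group} $\St_n(R)$ has generators $\xi_{ij}(a)$, for $1\leq i\neq j\leq n$ and $a\in R$, and relations
\begin{align*}
\xi_{ij}(a)\xi_{ij}(b)&=\xi_{ij}(a+b),\\
[\xi_{ij}(a),\xi_{jl}(b)]&=\xi_{il}(ab) &&\text{if } i\neq l,\\
[\xi_{ij}(a),\xi_{kl}(b)]&=1 &&\text{if } i\neq l \text{ and } j\neq k.
\end{align*}

\begin{te}[Krsti\'c and McCool \cite{KM99}]\label{KM}
If $R$ is a finitely presented ring and $n\geq 4$, then the group $\St_n(R)$ is finitely presented.
\end{te}

Given a central idempotent $e\in R$, let $S(e)$ be the subgroup of $\St_n(R)$ generated by the $\xi_{ij}(a)$ with $a\in eR$. We will need the following standard fact.

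\begin{lem}\label{steinberg}
The subgroup $S(e)$ is normal, and it is non-trivial if $e\neq 0$. There is a retraction $p_e:\St_n(R)\to S(e)$ that kills $S(e')$ for every central idempotent $e'$ with $ee'=0$.
\end{lem}

\begin{proof}
The map $a\mapsto ea$ is additive and multiplicative. Hence $\xi_{ij}(a)\mapsto\xi_{ij}(ea)$ defines an endomorphism $p_e$, which has the required properties. If $e\neq 0$, then $\xi_{12}(e)$ maps to a non-trivial elementary matrix in $\mathrm{GL}_n(R)$.

The subgroups $S(e)$ and $S(1-e)$ generate $\St_n(R)$, so it remains to see that they commute. Let $a\in eR$ and $b\in(1-e)R$. Since $ab=ba=0$, the relations show that $\xi_{ij}(a)$ commutes with $\xi_{kl}(b)$ whenever $(k,l)\neq(j,i)$. The remaining case follows from this one by writing $\xi_{ji}(b)=[\xi_{jm}(b),\xi_{mi}(1-e)]$ with $m\neq i,j$.
\end{proof}

\subsection{Thompson's group $V$}

The \emph{cylinder} of a finite binary word $p$ is the set of infinite binary words of the form $pw$. Thompson's group $V$ consists of the homeomorphisms of $\{0,1\}^{\N}$ that are given, on each cylinder of some finite partition into cylinders, by a prefix replacement $pw\mapsto qw$. It is infinite, simple and finitely generated (see \cite{CFP96}). The elements of $V$ supported in a given cylinder form a subgroup isomorphic to $V$. The following result is used only for the Hopf property in Theorem \ref{hopf}.

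\begin{te}[Corwin \cite{Cor13}]\label{corwin}
The restricted wreath product $\Z\wr\Z^2=(\bigoplus_{\Z^2}\Z)\rtimes\Z^2$ does not embed into $V$.
\end{te}

\section{Elementarily equivalent quotients}

This section is devoted to Theorem \ref{generic} and Corollary \ref{genus}. We fix a group $G$ with a sequence of direct factors $(S_i)$. For a tuple $g\in G^n$, we set \[\tau_r(g,i)=\tp_r(S_i,p_i(g)).\]

\subsection{Representative sets of factors}

\begin{de}
A set $I\subset\N$ is \emph{representative} if, for all $r,n\geq 0$ and all $g\in G^n$, every value that $\tau_r(g,i)$ takes for infinitely many $i\in\N$ is also taken for infinitely many $i\in I$.
\end{de}

A representative set is infinite, by the first assertion of Lemma \ref{FH}. The main step is the following result.

\begin{prop}\label{rep}
If the groups $S_i$ are pairwise elementarily equivalent and $I$ is representative, then $G_I$ is elementarily equivalent to $G$.
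\end{prop}

The idea is to answer an element of $G$ by its image in $G_I$, after correcting finitely many of its coordinates $p_i$. The $r$-types that occur in infinitely many coordinates need no correction, because $I$ is representative.

Fix a representative set $I$, and denote by $h\mapsto\bar h$ the quotient map $G\to G_I$. We say that a pair $(g,h)$ of $n$-tuples of $G$ is \emph{$r$-matched} if the following two conditions hold:
\begin{itemize}
\item $g$ and $h$ have the same image in $(G/N)^n$;
\item there is a bijection $\beta:\N\to I$ such that $\tau_r(g,i)=\tau_r(h,\beta(i))$ for every $i\in\N$.
\end{itemize}

\begin{lem}\label{match}
If $(g,h)$ is $r$-matched, then $\tp_r(G,g)=\tp_r(G_I,\bar h)$.
\end{lem}

\begin{proof}
We argue by induction on $r$, for all $n$ simultaneously. Suppose that $r=0$. Consider an atomic formula, and write it as $w=1$ for a word $w$. By Lemma \ref{basic}(1),
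\begin{align*}
w(g)=1 \text{ in } G\ &\Longleftrightarrow\ w(g)\in N \text{ and } w(p_i(g))=1 \text{ for all } i\in\N,\\
w(\bar h)=1 \text{ in } G_I\ &\Longleftrightarrow\ w(h)\in N \text{ and } w(p_i(h))=1 \text{ for all } i\in I.
\end{align*}
The two right-hand sides are equivalent because $(g,h)$ is $0$-matched.

Now suppose that $(g,h)$ is $(r+1)$-matched, by means of a bijection $\beta$. Let $x\in G$. By Lemma \ref{FH} and the induction hypothesis, it is enough to find two elements $y,y'\in G$ such that the pairs $((g,x),(h,y))$ and $((g,y'),(h,x))$ are $r$-matched.

Let $\mathcal{T}$ be the set of values taken by $\tau_r((g,x),i)$ for infinitely many $i\in\N$. Since $g$ and $h$ agree modulo $N$, one has $p_i(g)=p_i(h)$ for all but finitely many $i$. As $I$ is representative, it follows that $\mathcal{T}$ is also the set of values taken by $\tau_r((h,x),i)$ for infinitely many $i\in I$. There are only finitely many $r$-types of $(n+1)$-tuples, so there exists a finite set $E\subset\N$ such that
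\[\tau_r((g,x),i)\in\mathcal{T}\quad\text{and}\quad\tau_r((h,x),\beta(i))\in\mathcal{T}\qquad\text{for all } i\notin E.\]

For $i\in E$, the equality $\tau_{r+1}(g,i)=\tau_{r+1}(h,\beta(i))$ and Lemma \ref{FH} provide an element $y_i\in S_{\beta(i)}$ such that
\[\tp_r\bigl(S_{\beta(i)},(p_{\beta(i)}(h),y_i)\bigr)=\tau_r((g,x),i).\]
By Lemma \ref{basic}(2), there exists $y\in xN$ such that $p_{\beta(i)}(y)=y_i$ for $i\in E$ and $p_j(y)=p_j(x)$ for $j\notin\beta(E)$. Then $\tau_r((g,x),i)=\tau_r((h,y),\beta(i))$ for every $i\in E$. Furthermore, the two sequences
\[\bigl(\tau_r((g,x),i)\bigr)_{i\in\N\setminus E}\quad\text{and}\quad\bigl(\tau_r((h,y),j)\bigr)_{j\in I\setminus\beta(E)}\]
take their values in $\mathcal{T}$, and both take each of these values infinitely often. Therefore the restriction of $\beta$ to $E$ extends to a bijection $\N\to I$ showing that $((g,x),(h,y))$ is $r$-matched.

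The element $y'$ is obtained symmetrically. For $i\in E$, Lemma \ref{FH} gives $y'_i\in S_i$ such that $\tp_r(S_i,(p_i(g),y'_i))=\tau_r((h,x),\beta(i))$. One then takes $y'\in xN$ with $p_i(y')=y'_i$ for $i\in E$ and $p_i(y')=p_i(x)$ for $i\notin E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rep}]
Since the $S_i$ are pairwise elementarily equivalent, any bijection $\N\to I$ shows that the pair of empty tuples is $r$-matched, for every $r$. By Lemma \ref{match}, the groups $G$ and $G_I$ satisfy the same sentences.
\end{proof}

\subsection{Proofs of Theorem \ref{generic} and Corollary \ref{genus}}

\begin{proof}[Proof of Theorem \ref{generic}]
For an infinite set $X\subset\N$, the sets $I$ such that $I\cap X$ is infinite form a dense $G_\delta$ subset of $\{0,1\}^{\N}$. Since $G$ is countable, being representative amounts to countably many conditions of this kind. Hence the representative sets form a comeagre set, and Proposition \ref{rep} applies to each of them.
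\end{proof}

\begin{lem}\label{count}
Suppose that $G$ is finitely generated.
\begin{enumerate}
\item A given group is isomorphic to $G_I$ for at most countably many sets $I$.
\item If $\N\setminus I$ is infinite, then $G_I$ is not finitely presented.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J=\N\setminus I$. The kernel $N_J$ of $G\to G_I$ contains $S_j$ exactly when $j\in J$, so it determines $I$. Since there are only countably many morphisms from $G$ to a given countable group, (1) follows.

If $G_I$ is finitely presented, then $N_J$ is the normal closure of a finite subset of $G$, because $G$ is finitely generated. This subset lies in the normal subgroup $N_E$ for some finite set $E\subset J$. Hence $N_J=N_E$ and $J=E$, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{genus}]
A comeagre subset of $\{0,1\}^{\N}$ has cardinality $2^{\aleph_0}$, and only countably many sets $I$ are cofinite. So the first assertion follows from Theorem \ref{generic} and Lemma \ref{count}. If $G\simeq G\times S$, write $G=S_0\times K_0$, then $K_0=S_1\times K_1$, and so on, with $S_i\simeq S$ and $K_i\simeq G$. The $S_i$, with the associated projections, form a sequence of direct factors.
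\end{proof}

\section{A finitely presented example}

In view of Corollary \ref{genus}, proving Theorem \ref{main} comes down to finding a finitely presented group with a sequence of isomorphic direct factors.

\subsection{A ring with many central idempotents}

We first solve the corresponding problem for rings.

\begin{prop}\label{ring}
There exist a finitely presented ring $R$, an automorphism $\alpha$ of $R$, and non-zero, pairwise orthogonal central idempotents $(e_n)_{n\in\Z}$ of $R$ such that $\alpha(e_n)=e_{n+1}$ for every $n$.
\end{prop}

The presentation is modelled on the operation that replaces an operator $f$ by the direct sum $\varphi(f)$ of infinitely many copies of $f$, as in Wagoner's infinite sum rings \cite{Wag72}. If $y$ is the inclusion of one copy, $t$ shifts the copies and $x$ adds up some of them, then $xt^ny$ commutes with every $f$. Finitely many generators suffice because $\varphi^2$ is conjugate to $\varphi$.

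Let $F$ be the free ring on the fourteen letters
\[x,\ y,\ d,\ t,\ t',\ u,\ u',\qquad \bar x,\ \bar y,\ \bar d,\ \bar t,\ \bar t',\ \bar u,\ \bar u'.\]
Let $\varphi$ be the ring endomorphism of $F$ defined by $\varphi(g)=\bar g$ and $\varphi(\bar g)=u'\bar gu$, where $g$ ranges over the first seven letters. We define $R$ as the quotient of $F$ by the following relations, where in \eqref{R2} the letter $g$ ranges over all fourteen letters:
\begin{gather}
tt'=t't=1,\qquad \bar t\bar t'=\bar t'\bar t=1,\qquad uu'=u'u=1,\tag{R1}\label{R1}\\
gx=x\varphi(g),\qquad \varphi(g)t=t\varphi(g),\qquad \varphi(g)y=yg,\tag{R2}\label{R2}\\
\bar ttd=dt,\qquad dy=\bar yy,\qquad x\bar xd=x,\qquad x\bar x\bar td=x.\tag{R3}\label{R3}
\end{gather}
This is a finite presentation. Negative powers of $t$ and $\bar t$ stand for powers of $t'$ and $\bar t'$. The map $\varphi$ will only be applied to elements of $F$.

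We record two consequences of the relations. First, the elements $g\in F$ for which the three equalities \eqref{R2} hold in $R$ form a subring, so \eqref{R2} holds in $R$ for every $g\in F$. Second, $t$ commutes in $R$ with every barred letter, and the first relation of \eqref{R3} gives
\begin{equation}\label{dt}
dt^n=\bar t^{\,n}t^nd\qquad\text{for all } n\in\Z.
\end{equation}
For $n\in\Z$, we set $z_n=xt^ny\in R$.

\begin{lem}\label{central}
The elements $z_n$ are central, and $z_mz_n=z_n$ whenever $m\geq n$.
\end{lem}

\begin{proof}
For every $g\in F$, the relations \eqref{R2} give
\[gz_n=x\varphi(g)t^ny=xt^n\varphi(g)y=z_ng.\]
Next, \eqref{R2} applied to $g=xt^my$ gives $z_mx=x\bar x\bar t^{\,m}\bar y$. Using $\bar yy=dy$ and \eqref{dt}, one gets
\[z_mz_n=x\bar x\bar t^{\,m}\bar yt^ny=x\bar x\bar t^{\,m}t^ndy=x\bar x\bar t^{\,m-n}dt^ny.\]
By the last two relations of \eqref{R3}, this is equal to $z_n$ if $m=n$ or $m=n+1$. The general case follows by induction on $m$: if $z_mz_n=z_n$, then $z_{m+1}z_n=z_{m+1}z_mz_n=z_mz_n=z_n$.
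\end{proof}

\begin{lem}\label{shift}
There is an automorphism $\alpha$ of $R$ such that $\alpha(z_n)=z_{n+1}$ for every $n$.
\end{lem}

\begin{proof}
For $k=\pm1$, let $\alpha_k$ be the endomorphism of $F$ that sends $y$ to $t^ky$, sends $\bar y$ to $\bar t^{\,k}\bar y$, and fixes the other letters. We check that the images of the defining relations under $\alpha_k$ hold in $R$.

Observe first that $\alpha_k(\varphi(g))$ and $\varphi(\alpha_k(g))$ are equal in $R$, for every letter $g$. They are already equal in $F$ unless $g=\bar y$. In that case they are $u'\bar t^{\,k}\bar yu$ and $u'\bar t^{\,k}uu'\bar yu$, which agree by \eqref{R1}. Setting $f=\alpha_k(g)$, the images of the relations \eqref{R2} therefore read
\[fx=x\varphi(f),\qquad \varphi(f)t=t\varphi(f),\qquad \varphi(f)t^ky=t^kyf.\]
They follow from \eqref{R2} applied to $f$. The only other relation involving $y$ or $\bar y$ is $dy=\bar yy$, and by \eqref{dt} one has
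\[d(t^ky)=\bar t^{\,k}t^kdy=\bar t^{\,k}t^k\bar yy=(\bar t^{\,k}\bar y)(t^ky).\]
Hence $\alpha_1$ and $\alpha_{-1}$ induce endomorphisms of $R$, which are mutually inverse by \eqref{R1}. The first one maps $z_n$ to $z_{n+1}$.
\end{proof}

\begin{lem}\label{model}
One has $z_0\neq z_{-1}$.
\end{lem}

\begin{proof}
We construct an $R$-module. Let $M$ be the free abelian group whose basis is the set of all infinite sequences of integers. For such a sequence $\sigma$, we write $[n,\sigma]$ for the sequence obtained by inserting $n$ in front of $\sigma$, and $[m,n,\sigma]$ for $[m,[n,\sigma]]$. We extend this notation linearly to all $\sigma\in M$. The formula
\[\Phi(f)[n,\sigma]=[n,f\sigma]\]
defines a ring endomorphism $\Phi$ of $\mathrm{End}(M)$.

Fix a bijection $b:\Z^2\to\Z$. Put $\chi(n)=1$ for $n\geq 0$ and $\chi(n)=0$ for $n<0$. We let $F$ act on $M$ by
\begin{gather*}
x[n,\sigma]=\chi(n)\sigma,\qquad y\sigma=[0,\sigma],\qquad d[n,\sigma]=[n,n,\sigma],\\
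t[n,\sigma]=[n+1,\sigma],\qquad u[m,n,\sigma]=[b(m,n),\sigma].
\end{gather*}
The letters $t'$ and $u'$ act as the inverses of $t$ and $u$, and each letter $\bar g$ acts as $\Phi(g)$. The relations \eqref{R1} clearly hold.

For every $f\in\mathrm{End}(M)$, both $u^{-1}\Phi(f)u$ and $\Phi(\Phi(f))$ send $[m,n,\sigma]$ to $[m,n,f\sigma]$. Hence $\varphi(g)$ acts as $\Phi(g)$ for all fourteen letters $g$. The relations \eqref{R2} follow, since for every $f\in\mathrm{End}(M)$ one has
\begin{gather*}
fx[n,\sigma]=\chi(n)f\sigma=x\Phi(f)[n,\sigma],\\
\Phi(f)t[n,\sigma]=[n+1,f\sigma]=t\Phi(f)[n,\sigma],\\
\Phi(f)y\sigma=[0,f\sigma]=yf\sigma.
\end{gather*}
The relations \eqref{R3} hold as well:
\begin{gather*}
\bar ttd[n,\sigma]=[n+1,n+1,\sigma]=dt[n,\sigma],\qquad dy\sigma=[0,0,\sigma]=\bar yy\sigma,\\
x\bar xd[n,\sigma]=\chi(n)^2\sigma=x[n,\sigma],\qquad x\bar x\bar td[n,\sigma]=\chi(n)\chi(n+1)\sigma=x[n,\sigma].
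\end{gather*}
Thus $M$ is an $R$-module, on which $z_n$ acts as multiplication by $\chi(n)$. Since $\chi(0)\neq\chi(-1)$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ring}]
Set $e_n=z_n-z_{n-1}$. By Lemma \ref{central}, the $z_n$ are central and satisfy $z_mz_n=z_{\min(m,n)}$. Hence the $e_n$ are pairwise orthogonal central idempotents. By Lemma \ref{shift}, one has $e_n=\alpha^n(e_0)$, and $e_0\neq 0$ by Lemma \ref{model}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $R$, $\alpha$ and $(e_n)$ be given by Proposition \ref{ring}. The group $G=\St_4(R)$ is finitely presented by Theorem \ref{KM}. By Lemma \ref{steinberg}, the subgroups $S_n=S(e_n)$ and the retractions $p_{e_n}$, for $n\in\N$, form a sequence of direct factors of $G$. The automorphism $\xi_{ij}(a)\mapsto\xi_{ij}(\alpha(a))$ of $G$ maps $S_n$ onto $S_{n+1}$, so these factors are pairwise isomorphic. The theorem now follows from Corollary \ref{genus}.\qed

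\section{The word problem and the Hopf property}

We turn to Theorem \ref{hopf}. Let $s\in V$ be the element defined by
\[s(00w)=0w,\qquad s(01w)=10w,\qquad s(1w)=11w.\]
Put $v_n=1^n0$ for $n\geq 1$ and $v_n=0^{1-n}1$ for $n\leq 0$. The cylinders of the words $v_n$ are pairwise disjoint, their union is dense, and $s(v_nw)=v_{n+1}w$ for every $n\in\Z$. Let $A\simeq V$ be the subgroup of elements of $V$ supported in the cylinder of $v_0$. Note that $A$ commutes with $s^nAs^{-n}$ for every $n\neq 0$.

We identify $V$ with the diagonal subgroup of the Cartesian power $V^{\N}$, and we set
\[c=(s^i)_{i\in\N}\qquad\text{and}\qquad\Gamma=\langle V,c\rangle\subset V^{\N}.\]
The group $\Gamma$ is finitely generated. Let $S_i\simeq V$ be the $i$th coordinate subgroup of $V^{\N}$, and let $p_i$ be the projection onto $S_i$.

\subsection{The group $\Gamma$}

In the next lemma, a coordinate is isolated by means of a commutator. This is a classical device of B.\,H. and H. Neumann \cite{NN59}.

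\begin{lem}\label{nonhopf}
The $S_i$ form a sequence of direct factors of $\Gamma$, and $\Gamma$ is not Hopfian.
\end{lem}

\begin{proof}
Let $a,a'\in A$ be two elements that do not commute. For $n\in\N$, the $i$th coordinate of $[a,(s^{-n}c)a'(s^{-n}c)^{-1}]$ is $[a,s^{i-n}a's^{n-i}]$, which is non-trivial exactly when $i=n$. So $\Gamma\cap S_n$ is non-trivial. This subgroup is normalized by the diagonal, and $V$ is simple. Hence $S_n\subset\Gamma$, and the first assertion follows.

The shift $(g_0,g_1,\ldots)\mapsto(g_1,g_2,\ldots)$ fixes the diagonal and maps $c$ to $sc$. It therefore restricts to a surjective endomorphism of $\Gamma$, whose kernel is $S_0$.
\end{proof}

\begin{lem}\label{wp}
The group $\Gamma$ has solvable word problem.
\end{lem}

\begin{proof}
A \emph{run} of a finite binary word is a maximal block of equal letters. Words with at most $k$ runs can be coded by tuples of integers of a fixed length, recording the first letter and the lengths of the runs. In this coding, equality and concatenation are definable in Presburger arithmetic, effectively in $k$.

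By a \emph{table} for an element $g=(g_i)$ of $V^{\N}$, we mean a Presburger definable set $T$ of triples $(i,p,q)$, where $i\in\N$ and $p,q$ are words with a bounded number of runs, such that:
\begin{itemize}
\item if $(i,p,q)\in T$, then $g_i(pw)=qw$ for every infinite word $w$;
\item for each $i$, the cylinders of the words $p$ occurring in triples $(i,p,q)\in T$ have dense union.
\end{itemize}
Every element of the diagonal has a table. The set $\{(i,v_n,v_{n\pm i}) : i\in\N,\ n\in\Z\}$ is a table for $c^{\pm1}$. Given tables $T$ and $T'$ for $g$ and $g'$, one computes a table for $g'g$ by taking the following triples, where $m$ is a possibly empty word:
\begin{itemize}
\item $(i,pm,q')$, whenever $(i,p,q)\in T$ and $(i,qm,q')\in T'$;
\item $(i,p,q'm)$, whenever $(i,p,p'm)\in T$ and $(i,p',q')\in T'$.
\end{itemize}
The density condition holds because two cylinders that meet are nested, and because the intersection of two dense open sets is dense.

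Thus, from a word in the generators of $\Gamma$, one can compute a table $T$ for the element $g$ that it represents. One has $g=1$ if and only if $p=q$ for all $(i,p,q)\in T$. This is a sentence of Presburger arithmetic, which is a decidable theory.
\end{proof}

\subsection{Generic quotients of $\Gamma$ are Hopfian}

\begin{prop}\label{generichopf}
The group $\Gamma_I$ is Hopfian for every $I$ in a comeagre subset of $\{0,1\}^{\N}$.
\end{prop}

We will show that a surjective endomorphism of $\Gamma_I$ induces an injection of $I$ into itself, and that this injection is onto when $I$ is generic. We need two lemmas.

\begin{lem}\label{noquotient}
The group $\Gamma/N$ does not map onto $V$.
\end{lem}

\begin{proof}
Let $\rho:\Gamma\to V$ be a morphism that kills $N$. If $\rho$ kills the diagonal, then its image is cyclic and we are done. Otherwise, $\rho$ is injective on the diagonal, and we shall reach a contradiction.

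The elements $s$ and $c$ commute. Let $(k,l)\in\Z^2\setminus\{0\}$. The $i$th coordinate of $s^kc^l$ is $s^{k+li}$, and $k+li$ vanishes for at most one value of $i$. Hence $A$ commutes modulo $N$ with its conjugate by $s^kc^l$. Consequently, there is a morphism $A\wr\Z^2\to V$ that agrees with $\rho$ on $A$ and sends $(k,l)$ to $\rho(s^kc^l)$.

Its kernel $K$ intersects trivially each copy of $A$ in the base group $B=\bigoplus_{\Z^2}A$. So $K\cap B$ centralizes each of these copies, and is trivial since $A$ has trivial center. It follows that $K$ centralizes $B$, hence that $K=1$. As $A$ contains an element of infinite order, this contradicts Theorem \ref{corwin}.
\end{proof}

\begin{lem}\label{baire}
Let $\pi$ be a partial map from $\N$ to $\N$. For every $I$ in a dense open subset of $\{0,1\}^{\N}$, the following holds: if $\pi$ restricts to an injection $I\to I$, then $\pi(I)=I$.
\end{lem}

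\begin{proof}
Let $D$ be the set of integers $j$ such that $\pi(j)$ is undefined or different from $j$. If $D$ is finite, the conclusion holds for every $I$, because an injection of a set into itself that moves only finitely many points is onto.

Suppose that $D$ is infinite, and that $I\cap[0,m]$ has been prescribed for some $m$. It suffices to impose finitely many conditions on $I$ beyond $m$ that prevent $\pi$ from restricting to an injection $I\to I$. If $\pi(j)$ is undefined for some $j>m$, we require $j\in I$. If $\pi(j)>m$ for some $j\in D$ with $j>m$, we require $j\in I$ and $\pi(j)\notin I$. In the remaining case, $\pi$ maps the infinite set $D\setminus[0,m]$ into $[0,m]$, and we require $I$ to contain two elements of this set with the same image.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generichopf}]
Fix an epimorphism $q:L\to\Gamma$, where $L$ is a free group of finite rank. The subgroups $K_i=\ker(p_i\circ q)$ are pairwise distinct. With each endomorphism $\theta$ of $L$, we associate the partial map $\pi_\theta$ defined by
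\[\pi_\theta(j)=i\ \Longleftrightarrow\ \theta^{-1}(K_j)=K_i.\]
There are countably many such maps. Hence the sets $I$ that are representative and satisfy the conclusion of Lemma \ref{baire} for every $\pi_\theta$ form a comeagre set. Fix such a set $I$. For $i\in I$, we view $S_i$ as a subgroup of $\Gamma_I$ and $p_i$ as a retraction $\Gamma_I\to S_i$.

We claim that the kernels of these retractions have trivial intersection in $\Gamma_I$. Let $g\in\Gamma$ be such that $p_i(g)=1$ for all $i\in I$. Since $I$ is representative, only finitely many coordinates of $g$ are non-trivial. Hence $g$ belongs to $N_{\N\setminus I}$, which proves the claim.

Now let $f$ be a surjective endomorphism of $\Gamma_I$, and lift it to an endomorphism $\theta$ of $L$. Let $j\in I$. By Lemma \ref{noquotient}, the epimorphism $p_j\circ f:\Gamma_I\to S_j$ is non-trivial on $S_i$ for some $i\in I$. Since $S_i$ is normal and $V$ is simple, it maps $S_i$ isomorphically onto $S_j$. It also kills $\ker(p_i)$, because this subgroup commutes with $S_i$ and $S_j$ has trivial center. Therefore $\ker(p_j\circ f)=\ker(p_i)$, which means that $\pi_\theta(j)=i$.

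Thus $\pi_\theta$ maps $I$ into $I$. It is injective on $I$: since $f$ is onto, $\ker(p_j\circ f)$ determines $\ker(p_j)$, hence $j$. By the choice of $I$, one has $\pi_\theta(I)=I$. It follows that $\ker(f)$ is contained in $\ker(p_i)$ for every $i\in I$, and the claim shows that $f$ is injective.
\end{proof}

\subsection{Proof of Theorem \ref{hopf}}

The group $\Gamma$ satisfies (1) by Lemmas \ref{nonhopf} and \ref{wp}. By Theorem \ref{generic} and Proposition \ref{generichopf}, there is a comeagre set of $I$ for which $\Gamma_I$ is Hopfian and elementarily equivalent to $\Gamma$. By Lemma \ref{count}(1), these groups fall into uncountably many isomorphism classes. Only countably many finitely generated groups have solvable word problem, so one of these groups can be taken as $\Gamma'$.\qed

\section{$\exists^+$-elementary subgroups}

We conclude with the proof of Proposition \ref{down}. It follows André's argument in \cite[Section 5]{And19}; a retraction is obtained in a similar way in \cite[Section 3]{ALM19}.

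\begin{proof}[Proof of Proposition \ref{down}]
Let $G=\langle g_1,\ldots,g_n\mid r_1,\ldots,r_m\rangle$, and let $H=\langle h_1,\ldots,h_k\rangle$ be an $\exists^+$-elementary subgroup of $G$. Write $h_j=w_j(g_1,\ldots,g_n)$. The formula
\[\exists x_1\ldots\exists x_n\ \ \bigwedge_{i=1}^m r_i(x_1,\ldots,x_n)=1\ \wedge\ \bigwedge_{j=1}^k w_j(x_1,\ldots,x_n)=h_j\]
holds in $G$, hence in $H$. A witness in $H$ defines a morphism $\rho:G\to H$ fixing each $h_j$, that is, a retraction. In the quotient of $G$ by the normal closure of the $n$ elements $g_i^{-1}\rho(g_i)\in\ker(\rho)$, every element $g$ has the same image as $\rho(g)$. So this normal closure is equal to $\ker(\rho)$, and $H\simeq G/\ker(\rho)$ is finitely presented.

Finally, suppose that a finitely generated group $H$ realizes the same types as $G$. Sending a generating tuple of $H$ to a tuple of $G$ with the same type defines an isomorphism from $H$ onto an elementary subgroup of $G$, and the first assertion applies.
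\end{proof}

\begin{rem}
We do not know whether a finitely generated elementary \emph{extension} of a finitely presented group must be finitely presented. The quotient maps $G\to G_I$ behind Theorem \ref{main} are not injective, so they do not decide this question.
\end{rem}

\end{document}
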